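\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{localthm}{Local Limit Theorem}
\newtheorem*{distthm}{Distance Theorem}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\stir}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Local limits and distances for random square-tiled surfaces of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the flat metric of a random square-tiled surface with $n$ squares and genus $g$, where $g/n\to\theta\in(0,1/2)$. We prove that the surface converges locally to an explicit random plane whose cone angles are independent and geometrically distributed. We then prove that the distance between two random points is $(1+o(1))\log(n)/h$, where $h=h(\theta)$ is given by an explicit sum over $\ZZ^2$.
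\end{abstract}
\maketitle

A \emph{square-tiled surface} (STS) is made of finitely many unit squares, with right sides glued to left sides and top sides glued to bottom sides by translations. It carries a flat metric whose cone angles are multiples of $2\pi$. This paper asks what that metric looks like when the surface is chosen at random.

Two ways of choosing have been studied. Shrestha \cite{Shr} glues $n$ squares according to a uniformly random pair of permutations. He proves a local central limit theorem for the genus and finds the limiting law of the cone angles. In this model the genus is nearly the largest possible, about $n/2-\log(n)/2$, and roughly $\log n$ enormous cone points share all the corners. At the other extreme, fixing the genus and letting $n\to\infty$ produces the Masur--Veech measure. Its large genus behavior has been studied through volumes \cite{Agg}, cylinders \cite{DGZZ}, covering radii \cite{MRR} and local limits \cite{BRV}.

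We treat the range in between, where the genus is proportional to the number of squares. Let $S_{n,g}$ be the random surface of \cite{Shr}, conditioned to be connected and of genus $g$. Equivalently, it is uniform among connected genus $g$ surfaces with $n$ squares, one of which is marked. Throughout, $n\to\infty$ and $g/n\to\theta\in(0,1/2)$. Define $z\in(0,1)$ and $h>0$ by
\begin{equation}\label{eq:constants}
\frac{1-z}{z}\log\frac1{1-z}=1-2\theta,\qquad\qquad \sum_{w\in\ZZ^2}e^{-h|w|}=\frac1z ,
\end{equation}
where $|w|$ is the Euclidean norm.

\subsection*{Local geometry of random STSs}
Say that a vertex has \emph{degree} $k$ if its cone angle is $2\pi k$. Let $\Pi_z$ be the infinite, simply connected STS built by moving outwards from a root and giving each new vertex, independently, degree $k\ge1$ with probability $(1-z)z^{k-1}$. Section \ref{sec:plane} has the precise construction.

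\begin{localthm}
Fix $R>0$ and a rooted ball $B$ of radius $R$. Consider the proportion of squares of $S_{n,g}$ for which the ball of radius $R$ about the bottom left corner is isomorphic to $B$. This proportion converges in probability to the probability that the ball of radius $R$ about the root of $\Pi_z$ is isomorphic to $B$.
\end{localthm}

As a consequence we count the saddle connections with any given holonomy vector (Corollary \ref{cor:hol}).

For triangulations of high genus, the existence of a local limit was conjectured by Benjamini and Curien and proved by Budzinski and Louf \cite{BL}. Results on general maps do not apply to STSs, in which the number of squares around every vertex is a multiple of four. The usual method of cutting out a piece and filling in the holes also fails, because a boundary curve has a holonomy and encloses a signed area. The closest result for translation surfaces is the announcement of Bowen--Rafi--Vallejos \cite{BRV} that Masur--Veech random surfaces converge locally to a Poisson translation plane. The plane $\Pi_z$ is a lattice counterpart of theirs.

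\subsection*{Distances on random STSs}
Our main result concerns the global geometry.

\begin{distthm}
Let $p,q$ be independent uniform points of $S_{n,g}$, and let $d$ be the flat distance. Then
$$\frac{d(p,q)}{\log n}\longrightarrow\frac1h\qquad\text{in probability.}$$
\end{distthm}

For example, if $g\sim n/4$ then $z\approx0.715$ and $h\approx 2.70$, so two typical points are about $0.37\log n$ apart.

Masur--Rafi--Randecker \cite{MRR} began the study of the size of a random translation surface of large genus, with an upper bound for the covering radius in the minimal stratum. For high genus triangulations, Budzinski--Chapuy--Louf \cite{BCL} proved that distances have order $\log n$ and conjectured that the ratio converges. Sharp constants are known for random Belyi surfaces \cite{BCP}, where the gluings can be revealed one at a time. Conditioning on the genus destroys that independence. To our knowledge, not even the order of typical distances in $S_{n,g}$ was known.

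We do not determine the diameter, for which the theorem gives only a lower bound, and we do not treat $\theta=0$. As $\theta\to0$ one has $h\sim\sqrt{8\pi\theta}$. This suggests that typical distances on a Masur--Veech random surface of area one in the principal stratum are asymptotic to $\log(g)/\sqrt{8\pi g}$, but we do not prove it.

The proofs rest on two ideas. The first is to split off part of a cone point and slide it across the surface, a lattice version of the shrinking of saddle connections of Eskin--Masur--Zorich \cite{EMZ}. This is an exact bijection, and it gives the local limit and the lower bound on distances. The second gives the upper bound. A count of maps shows that small pieces of the surface carry little homology, in the spirit of the planarity argument of \cite{BL}. We apply this to the level sets of a doubly stochastic rescaling of $e^{-h'd}$ with $h'<h$. In this way estimates about a positive proportion of the surface control balls of every size, and no exploration up to distance $\log n$ is needed.

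Section \ref{sec:background} describes the model and collects estimates on permutations. Section \ref{sec:topology} proves three results on the topology of $S_{n,g}$. The Local Limit Theorem is proved in Section \ref{sec:local} and the Distance Theorem in Section \ref{sec:distance}.

\section{Background}\label{sec:background}

We write w.h.p.\ for ``with probability tending to $1$''. The constants $c,C>0$ may depend on $\theta$ and may change from line to line. We put $m=z/(1-z)$, so that \eqref{eq:constants} gives
\begin{equation}\label{eq:malthus}
m\sum_{w\in\ZZ^2\setminus\{0\}}e^{-h|w|}=1 .
\end{equation}

\subsection{The randomizing model}
A pair $(\sigma,\tau)\in S_n\times S_n$ defines an STS: glue the right side of square $x$ to the left side of $\sigma(x)$, and its top side to the bottom side of $\tau(x)$. Permutations are composed from right to left. Let $\kappa=\sigma\tau\sigma^{-1}\tau^{-1}$. Two squares have the same bottom left corner exactly when they lie in the same cycle of $\kappa$, and the degree $k(x)$ of the bottom left corner of $x$ is the length of that cycle \cite{Shr}. A connected surface therefore has genus $g$ exactly when $\kappa$ has
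$$s=n-2g+2$$
cycles. Let $\Omega$ be the set of transitive pairs with this property. Then $S=S_{n,g}$ is the surface of a uniform element of $\Omega$. We write $V$ for its set of $s$ vertices, including those of degree $1$.

A \textbf{prong} is a germ of a straight ray leaving a vertex. There are $n$ prongs in each direction. Turning counterclockwise through a fixed angle is a bijection between the prongs of two directions. Turning through $2\pi$ permutes the prongs of one direction, and we call this the \textbf{turning permutation}. Its cycles are the vertices. The prongs in direction $\pi/4$ correspond to the squares, and on them the turning permutation is $\kappa^{-1}$.

The universal cover of $S$ is a CAT(0) space \cite{BH}. A path in it is the unique shortest path between its ends if and only if it is straight away from vertices and makes an angle at least $\pi$ on both sides at each vertex it passes. The angles of a triangle add up to at most $\pi$. The distance from a point $o$ strictly increases along a geodesic that leaves a point $p$ at an angle at least $\pi/2$ from $[p,o]$. We call a ball in $S$ \textbf{embedded} if the ball of the same radius about a lift of its center maps injectively to $S$.

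\subsection{The limit plane}\label{sec:plane}
Consider a complete, simply connected STS with a root square, and let $o$ be the bottom left corner of that square. The \textbf{address} of a vertex $v$ is the list of lengths and angles along $[o,v]$. The first angle is measured from the bottom side of the root square, and later ones counterclockwise from the preceding segment. List the vertices $o=v_0,v_1,\dots$ by distance from $o$, breaking ties lexicographically by address.

A geodesic that reaches a vertex of degree $k$ can be continued in an interval of directions of length $2\pi(k-1)$. So, as a ball about $o$ grows, each vertex it meets inserts a sector of that angle. The degrees of $v_0,\dots,v_{i-1}$ thus determine the address of $v_i$ and the ball of radius $d(o,v_i)$, and every sequence of degrees defines such a surface. We obtain $\Pi_z$ by taking the degrees independent with
$$\Pr[k(v_i)=k]=(1-z)z^{k-1}.$$
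Equivalently, independent degrees are attached to all possible addresses. This law is determined by its moments $\EE\binom{k-1}{j}=m^j$.

\subsection{Tools from representation theory}
Let $T(\kappa)$ be the number of pairs with commutator $\kappa$, and $T^{\rm tr}(\kappa)$ the number of transitive ones. By Frobenius's formula,
$$T(\kappa)=n!\sum_{\lambda\vdash n}\frac{\chi_\lambda(\kappa)}{\chi_\lambda(1)} .$$
Roichman \cite{Roi} proved that there are absolute constants $b>0$ and $0<q<1$ such that, for $n>4$,
$$\frac{|\chi_\lambda(\kappa)|}{\chi_\lambda(1)}\le\max\{\lambda_1/n,\ \lambda_1'/n,\ q\}^{\,b\,|{\rm supp}\,\kappa|}.$$
Put $j(\lambda)=n-\max(\lambda_1,\lambda_1')$. If $\kappa$ moves at least $c_0n$ points, it follows that
\begin{equation}\label{eq:roichman}
|\chi_\lambda(\kappa)|\le e^{-c\,j(\lambda)}\chi_\lambda(1)
\end{equation}
with $c=c(c_0)>0$. At most $2p(j)$ partitions have $j(\lambda)=j$, where $p(j)=e^{O(\sqrt j)}$ is the partition function.

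\begin{lemma}\label{lem:count}
Fix $c_0>0$. Uniformly over even $\kappa\in S_n$ moving at least $c_0n$ points,
$$T(\kappa)=O(n!)\qquad\text{and}\qquad T^{\rm tr}(\kappa)=(2+o(1))\,n!.$$
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:roichman}. Let $\kappa$ have $F=fn$ fixed points, and let $P(x)=\sum_jp(j)x^j$. For fixed $\nu\vdash j$, the character $\chi_{(n-j,\nu)}$ is a fixed polynomial in the cycle counts, of weighted degree $j$, when the number of $i$-cycles has weight $i$ \cite[I.7, Example 14]{Mac}. Its normalized value at $\kappa$ is therefore $f^j+O(1/n)$. Transposed partitions contribute equally, as $\kappa$ is even. By dominated convergence, $T(\kappa)/n!=2P(f)+o(1)$.

Let $U(\kappa)$ count the pairs with no orbit inside the fixed set of $\kappa$, and let $\kappa_a$ be $\kappa$ with $a$ fixed points deleted. There are $a!\,p(a)$ commuting pairs in $S_a$, so $T(\kappa)=\sum_a\binom Fa a!\,p(a)U(\kappa_a)$. Write $1/P(x)=\sum_ae_ax^a$, where $|e_a|\le1$ by Euler's pentagonal theorem. Inverting the relation gives
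$$\frac{U(\kappa)}{n!}=\sum_{a\le F}e_a\,\frac{F(F-1)\cdots(F-a+1)}{n(n-1)\cdots(n-a+1)}\cdot\frac{T(\kappa_a)}{(n-a)!}=2+o(1),$$
since the terms are dominated by $C(1-c_0)^a$.

An intransitive pair counted by $U(\kappa)$ has an invariant set $A$ of size $a\le n/2$ containing a point moved by $\kappa$. Let $r_a$ be the probability that a uniform $a$-set is $\kappa$-invariant and contains such a point. For fixed $a$ we have $r_a=O(1/n)$. In general $r_a\le C\sqrt a\,e^{-c_0a/3}$. Indeed, there are at least $c_0n/3$ disjoint pairs $\{x,\kappa x\}$ of distinct points. A set that contains each point independently with probability $a/n$ splits each pair with probability at least $a/n$, and has size $a$ with probability at least $c/\sqrt a$.

Now $T(\kappa|_A)\le a!\,p(a)$. Also $T(\kappa|_{A^c})$ is at most $C(n-a)!$ if $a\le c_0n/2$, and at most $p(n)(n-a)!$ otherwise. The number of these intransitive pairs, divided by $n!$, is thus at most
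$$C\sum_{a\le c_0n/2}p(a)r_a+p(n)^2\sum_{c_0n/2<a\le n/2}r_a=o(1).\qedhere$$
\end{proof}

Every permutation with $s$ cycles is even and moves at least $2g-2$ points. Hence
\begin{equation}\label{eq:omega}
|\Omega|\sim2\,n!\stir ns ,
\end{equation}
where $\stir ns$ is the number of such permutations. Moreover, the law of $\kappa$ has bounded density with respect to the uniform law on them. The next lemma lets us treat $\sigma$ as uniform and independent of $\kappa$, for events of exponentially small probability.

\begin{lemma}\label{lem:decouple}
Fix $\eps>0$. For each $\kappa$ with $s$ cycles let $E_\kappa\subset S_n$ satisfy $|E_\kappa|\le e^{-2\eps n}n!$. Then w.h.p.\ $\sigma\notin E_\kappa$.
\end{lemma}

\begin{proof}
Condition on $\kappa$, and let $Z(\sigma)$ be the order of the centralizer of $\sigma$. At most $Z(\sigma)$ permutations $\tau$ satisfy $\tau\sigma^{-1}\tau^{-1}=\sigma^{-1}\kappa$. So each value of $\sigma$ has probability at most $CZ(\sigma)/n!$, and it suffices to show that w.h.p.\ $Z(\sigma)\le e^{\eps n}$.

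By Frobenius's formula for products of classes, the number of pairs with commutator $\kappa$ and with $\sigma$ of cycle type $\nu$ is
$$\frac{n!}{Z(\nu)}\sum_\lambda\chi_\lambda(\nu)^2\,\frac{\chi_\lambda(\kappa)}{\chi_\lambda(1)} .$$
The terms with $j(\lambda)\le n^{2/3}$ contribute $e^{o(n)}$ to the sum, because $\chi_\lambda(1)\le n^{j(\lambda)}$. The others contribute at most $e^{-cn^{2/3}}Z(\nu)$, by \eqref{eq:roichman} and $\sum_\lambda\chi_\lambda(\nu)^2=Z(\nu)$. So $\sigma$ has type $\nu$ with probability at most $e^{o(n)}/Z(\nu)+Ce^{-cn^{2/3}}$. Now sum over the $e^{O(\sqrt n)}$ types with $Z(\nu)>e^{\eps n}$.
\end{proof}

\subsection{Permutation statistics}
Define $z_n$ and $h_n$ by \eqref{eq:constants} with $s/n$ in place of $1-2\theta$, and let $m_n=z_n/(1-z_n)$. These converge to $z$, $h$ and $m$. From now on, a \emph{uniform square} is chosen independently of the surface.

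\begin{lemma}\label{lem:stats}\leavevmode
\begin{enumerate}
\item For all $J\ge0$ we have $\stir n{s+J}\le C(m_n/n)^J\stir ns$.
\item For a uniform square $x$ we have $\Pr[k(x)=k]\le Cz_n^k$. The proportion of squares with $k(x)=k$ converges in probability to $(1-z)z^{k-1}$.
\item For a uniform square $x$ and fixed $j$,
$$\lim_{L\to\infty}\limsup_{n\to\infty}\ \EE\,\Big|\frac1L\sum_{t<L}\binom{k(\sigma^tx)-1}{j}-m^j\Big|=0 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell=-\log(1-z_n)$, and let $\xi_1,\xi_2,\dots$ be independent with $\Pr[\xi_i=k]=z_n^k/(k\ell)$. Their mean is $m_n/\ell=n/s$. The exponential formula gives
$$\stir n{s'}=\frac{n!}{s'!}\,\ell^{s'}z_n^{-n}\Pr[\xi_1+\dots+\xi_{s'}=n].$$
It also shows that the cycle lengths of a uniform permutation with $s$ cycles, in random order, have the law of $\xi_1,\dots,\xi_s$ conditioned to have sum $n$.

By the local limit theorem for lattice sums, $\Pr[\xi_1+\dots+\xi_s=n]\ge c/\sqrt n$, while a sum of $s'\ge s-1$ terms takes any given value with probability at most $C/\sqrt n$. This proves (1), since $\ell/s=m_n/n$. It also shows that conditioning changes the probability of $\xi_1=k$ by at most a constant factor, which gives the bound in (2). The convergence in (2) holds because the law of large numbers has exponentially small failure probability.

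For (3), fix $t\ge1$ and a bounded function $\phi$, and consider $\frac1n\sum_x\phi(k(x))\phi(k(\sigma^tx))$. If $\sigma$ is uniform and independent of $\kappa$, its conditional mean is $(\frac1n\sum_x\phi(k(x)))^2+o(1)$. It changes by $O(t/n)$ when $\sigma$ is multiplied by a transposition. By the bounded differences inequality for permutations \cite{McD}, any fixed deviation has probability at most $e^{-c'n}$. By Lemma \ref{lem:decouple}, such deviations have probability $o(1)$ in our model. So the variables $\phi(k(\sigma^tx))$ are asymptotically uncorrelated. Chebyshev's inequality, and truncation using (2), give (3).
\end{proof}

\begin{lemma}\label{lem:tight}
Fix $R$. In the universal cover of $S$, the number of squares meeting the ball of radius $R$ about a corner of a lift of a uniform square is tight.
\end{lemma}

\begin{proof}
If $x$ is uniform, then so is its image under any fixed word in $\sigma,\tau$. The corners of that image therefore have tight degrees. Start from $x$ and repeatedly add all squares that share a vertex with those already present. By induction, after any fixed number of rounds all squares present are reached by words of tight length. After $\lceil R\rceil+1$ rounds they include all squares meeting the ball.
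\end{proof}

\section{Proof of Topology results}\label{sec:topology}

\subsection{Expansion}
\begin{proposition}\label{prop:expand}
For every $\delta\in(0,1/2)$ there are $\eps>0$ and $\rho<\infty$ such that w.h.p.\ the following hold.
\begin{enumerate}
\item Every set $A$ of squares with $\delta n\le|A|\le(1-\delta)n$ satisfies $|\sigma A\setminus A|+|\tau A\setminus A|\ge\eps n$.
\item For every set $W$ of at least $\delta n$ vertices, all but $\delta n$ squares, and hence all but $\delta n$ vertices, lie within distance $\rho$ of $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $A$ violates (1), then $|\sigma A\setminus A|\le\eps n$ and $|\kappa A\setminus A|\le2\eps n$. Fix $\kappa$ and $a=|A|$. There are at least $\theta n/2$ disjoint pairs $\{x,\kappa x\}$ of distinct points, and $A$ splits at most $4\eps n$ of them. A set containing each point independently with probability $a/n$ splits each pair with probability at least $\delta$. It has size $a$ with probability at least $1/(n+1)$. If $\eps\le\delta\theta/16$, Chernoff's bound shows that there are at most $(n+1)e^{-\delta\theta n/16}\binom na$ candidates for $A$.

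For each candidate, the proportion of $\sigma\in S_n$ with $|\sigma A\setminus A|\le\eps n$ is at most $\big(\sum_{i\le\eps n}\binom ni\big)^2/\binom na$. For small $\eps$ the union over $a$ and $A$ is an exponentially small proportion of $S_n$. Lemma \ref{lem:decouple} gives (1).

For (2), start with the squares whose bottom left corner lies in $W$, and repeatedly replace $A$ by $A\cup\sigma A\cup\tau A$. Each step adds at least $\eps n/2$ squares until fewer than $\delta n$ remain.
\end{proof}

\subsection{Homology carried by small pieces}
For a graph $H$ drawn in $S$, let $\rk H$ be the rank of the map $H_1(H;\RR)\to H_1(S;\RR)$. If $H$ is embedded, the kernel of this map has dimension one less than the number of components of $S\setminus H$. The \emph{dual graph} joins the centers of adjacent squares.

\begin{proposition}\label{prop:rank}
There is $C_0$ such that for every fixed $M\ge2$ the following holds w.h.p. If $H$ is a subgraph of the $1$-skeleton of $S$, or of the dual graph, and each component of $H$ has at most $n/M$ edges, then $\rk H\le C_0n/\log M$.
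\end{proposition}

\begin{proof}
We treat the $1$-skeleton, as the same argument applies to the dual map. An STS with a marked square is determined by the underlying rooted map, which has $2n$ edges and genus $g$. We count the maps containing such a subgraph $H$ with $\rk H\ge b$, using a tree--cotree decomposition \cite{Epp}.

Choose a spanning tree in each component of $H$, and extend the resulting forest $F$ to a spanning tree $T$ of the map. Choose a set $L_0$ of $b$ edges of $H\setminus F$ whose fundamental cycles are independent in $H_1(S;\RR)$. Then $T\cup L_0$ does not separate $S$, so some spanning tree of the dual graph crosses none of its edges. Let $L\supset L_0$ be the set of edges that are neither in $T$ nor crossed by this dual tree. Then $|L|=2g$, the map $T\cup L$ has one face, and the remaining edges are non-crossing chords of that face.

The map is therefore determined by the following data.
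\begin{itemize}
\item The plane tree $T$ with the $4g$ half-edges of $L$ attached, and with $F$ and the half-edges of $L_0$ marked. There are at most $C^n$ choices.
\item The pairing of the half-edges. A half-edge of $L_0$ is paired with one of at most $2n/M$ marked half-edges on the same component of $F$. So there are at most $(2n/M)^b(4g)^{2g-b}$ choices.
\item The chords and the root. There are at most $C^n$ choices.
\end{itemize}
This gives at most $C^nn^{2g}M^{-b}$ maps. By \eqref{eq:omega}, the total number of surfaces with a marked square is $|\Omega|/(n-1)!\ge\stir ns$. Counting the permutations in which $1,\dots,s$ lie in different cycles gives $\stir ns\ge s^{n-s}\ge c^nn^{2g}$. So the probability that such an $H$ exists is at most $C^nM^{-b}$, which tends to $0$ for $b=\lceil C_0n/\log M\rceil$ and $C_0$ large.
\end{proof}

\subsection{Short loops}
\begin{proposition}\label{prop:planar}
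Fix $R$. The ball of radius $R$ about the bottom left corner of a uniform square is w.h.p.\ embedded.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{lem:tight}, there are $\delta,\Delta>0$ such that, along a subsequence and with probability at least $\delta$, at least $\delta n$ squares lie within $\Delta$ steps of a non-contractible closed walk of length at most $\Delta$ in the dual graph. Such a walk contains a non-contractible simple cycle. The dual graph is $4$-regular, so we can choose $N\ge\delta'n$ disjoint non-contractible simple cycles of length at most $\Delta$. We may assume that Propositions \ref{prop:expand} and \ref{prop:rank} hold, with $M\to\infty$ slowly. Then the union of the cycles has rank $b=o(n)$.

The cycles cut $S$ into $N-b+1$ regions, none of which is a disc. Each region retracts onto the subcomplex formed by the cells it contains, and these subcomplexes are disjoint. At most $2n/A$ of them have more than $A$ edges. Each region of positive genus among the others adds at least $2$ to the rank of their union, so by Proposition \ref{prop:rank} there are $o(n)$ of these for every fixed $A$. Hence only $o(n)$ regions have positive genus.

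Let $\beta$ denote the number of boundary circles of a region. Summing over the regions gives $\sum(\beta-2)=2b-2=o(n)$. Regions with $\beta=1$ have positive genus. It follows that the regions other than annuli have $o(n)$ boundary circles in total. So all but $o(n)$ of the cycles have annuli on both sides, and the annuli form $o(n)$ chains.

Go through the chains in order, collecting annuli until their closed union contains half of the cycles. This union is bounded by $o(n)$ cycles. Let $A'$ be the set of squares whose centers lie in it. Both $A'$ and its complement have at least $N/3$ elements, and only $o(n)$ edges of the dual graph join them. This contradicts Proposition \ref{prop:expand}(1).
\end{proof}

\section{Proof of the Local Limit Theorem}\label{sec:local}

Let $x$ be a uniform square. Root the universal cover of $S$ at a lift of $x$, and list its vertices $o=v_0,v_1,\dots$ as in Section \ref{sec:plane}. We show by induction on $i$ that the degrees of $v_0,\dots,v_i$ converge in law to independent geometric variables. The case $i=0$ is Lemma \ref{lem:stats}(2).

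Let $i\ge1$, and let $D$ be the event that $v_0,\dots,v_{i-1}$ have prescribed degrees. On $D$ the address of $v=v_i$ is fixed. By the method of moments it suffices to prove that, for every $j\ge1$,
\begin{equation}\label{eq:moment}
\EE\Big[\one_D\binom{k(v)-1}{j}\Big]=m^j\Pr[D]+o(1).
\end{equation}

\subsection{A row leading away from the root}
Assume that the last segment of $[o,v]$ has non-negative horizontal component. The other case is the same after rotating the picture by $\pi$. Starting from the direction of $[v,o]$, turn clockwise at $v$ until first entering a square whose bottom left corner is $v$. Call this square $y$. The sides crossed when we follow $[o,v]$ slightly to one side and then turn in this way depend only on the address of $v$. So on $D$, the square $y$ is the image of $x$ under a fixed word in $\sigma,\tau$, and that image is uniform.

Let $u_t$ be the bottom left corner of $\sigma^ty$, so that $u_0=v$. The bottom sides of these squares form a geodesic ray. Every rightward side at $v$ makes an angle at least $\pi/2$ with $[v,o]$, so the distance from $o$ increases along each of them and along the ray. For $t\ge1$, the triangle $o\,v\,u_t$ has an angle at most $\pi/2$ at $u_t$. Hence every horizontal side at $u_t$, except the one leading back to $u_{t-1}$, makes an angle at least $\pi/2$ with $[u_t,o]$. We conclude:
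\begin{equation}\label{eq:away}
\begin{gathered}
\text{for $t\ge0$, the rightward sides at $u_t$ and the leftward sides at $u_{t+1}$}\\
\text{meet the closed ball of radius $d(o,v)$ about $o$ at most in $v$.}
\end{gathered}
\end{equation}

\subsection{Sliding along the row}
Call a cycle $\zeta$ of length $j+1$ a \textbf{subcycle} of $\kappa$ if its points lie in one cycle of $\kappa$, in the same cyclic order. In that case $\kappa\zeta^{-1}$ and $\zeta^{-1}\kappa$ have $j$ more cycles than $\kappa$. Conversely, if the points of $\zeta$ lie in distinct cycles of a permutation $\kappa^\circ$, then $\zeta\kappa^\circ$ and $\kappa^\circ\zeta$ have $j$ fewer cycles than $\kappa^\circ$ and have $\zeta$ as a subcycle.

Let $\mathcal A_t$ be the set of tuples $(\sigma,\tau,x,\zeta)$ such that $(\sigma,\tau)\in\Omega$, the event $D$ holds, and $\zeta$ is a subcycle of $\kappa$ of length $j+1$ containing $\sigma^ty$. Then
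$$\frac{|\mathcal A_t|}{n|\Omega|}=\EE\Big[\one_D\binom{k(\sigma^ty)-1}{j}\Big].$$
Call a tuple \emph{tame} if the ball of radius $d(o,v)+t+3$ about $o$ is embedded. By Proposition \ref{prop:planar}, Lemma \ref{lem:stats}(2) and the Cauchy--Schwarz inequality, $\mathcal A_t$ and $\mathcal A_{t+1}$ contain $o(n|\Omega|)$ tuples that are not tame.

Consider the invertible transformation
$$\tau'=\zeta\tau,\qquad\zeta'=\sigma\zeta\sigma^{-1},$$
which keeps $\sigma$ and $x$. The new commutator is $\kappa'=\zeta'\,\kappa\zeta^{-1}$. Geometrically, we cut along the bottom sides of the squares of $\zeta$ and reglue them cyclically.

Take a tame tuple in $\mathcal A_t$. The sides that we cut are rightward sides at $u_t$. Their right ends are distinct from each other and from $u_t$, so the points of $\zeta'$ lie in distinct cycles of $\kappa\zeta^{-1}$. Hence $\kappa'$ has $s$ cycles and has $\zeta'$ as a subcycle. The new surface is connected, since we cut along an embedded tree. By \eqref{eq:away}, the open ball of radius $d(o,v)$ and the degrees of $v_0,\dots,v_{i-1}$ are unchanged. So is $y$, because the turn that defines it crosses no rightward side at $v$. The new tuple therefore lies in $\mathcal A_{t+1}$.

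The inverse transformation cuts along leftward sides at $u_{t+1}$. By the same reasoning it maps the tame tuples of $\mathcal A_{t+1}$ into $\mathcal A_t$. Thus $|\mathcal A_t|=|\mathcal A_{t+1}|+o(n|\Omega|)$, and for every fixed $L$,
$$\EE\Big[\one_D\binom{k(v)-1}{j}\Big]=\EE\Big[\one_D\cdot\frac1L\sum_{t<L}\binom{k(\sigma^ty)-1}{j}\Big]+o(1).$$
Letting $L\to\infty$ and applying Lemma \ref{lem:stats}(3) proves \eqref{eq:moment}.

Together with Proposition \ref{prop:planar}, this shows that the ball about a uniform square converges in law to the ball of $\Pi_z$. Now take a second, independent uniform square $x'$. By Lemma \ref{lem:tight}, balls of any fixed radius about $x$ and $x'$ are w.h.p.\ disjoint, and we may add this to the definition of tame. The sliding then leaves the ball about $x'$ unchanged, so $D$ may also prescribe that ball. The case $i=0$ still holds, by the convergence in probability in Lemma \ref{lem:stats}(2). Hence the two balls are asymptotically independent. The proportion in the theorem has the right limiting mean and vanishing variance, which completes the proof. \qed

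\subsection{Holonomy vectors}
\begin{corollary}\label{cor:hol}
Let $w\in\ZZ^2\setminus\{0\}$ be $t$ times a primitive vector, with $t\ge1$. The number of saddle connections of $S_{n,g}$ with holonomy $w$, divided by $n$, converges in probability to $z^2(1-z)^{t-1}$.
\end{corollary}

\begin{proof}
One of the $n$ prongs in the direction of $w$ starts such a saddle connection exactly when its base is a cone point, the next $t-1$ vertices along it have degree $1$, and the vertex after those is a cone point. In $\Pi_z$ these events are independent.
\end{proof}

\section{Proof of the Distance Theorem}\label{sec:distance}

\subsection{The lower bound}
\begin{proposition}\label{prop:first}
For $1\le r\le(\log n)^2$, the expected number of ordered pairs of distinct vertices of $S$ at distance at most $r$ is at most $Cnre^{h_nr}$.
\end{proposition}

\begin{proof}
For each such pair $(y,o)$ choose a shortest path $\gamma$ from $y$ to $o$. The vertices on $\gamma$ divide it into segments with primitive holonomy. At an intermediate vertex, let $\bar e$ be the prong pointing back along $\gamma$ and $f$ the prong pointing forward. Let $\psi\in(-\pi,\pi]$ be the angle from the direction of $\bar e$ to the direction of $f$, and let $\bar f$ be the result of turning $f$ through $-\psi$. Thus $\bar e$ and $\bar f$ are parallel prongs at the same vertex.

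Call the vertex a \textbf{turn} if $\bar f\ne\bar e$. Since $\gamma$ makes angles at least $\pi$, at any other vertex $\psi=\pi$ and $\gamma$ goes straight on. If there are $J$ turns, the \textbf{itinerary} of $\gamma$ is the list $(w_0,\dots,w_J)$ of holonomies of the straight pieces between them. These are nonzero lattice vectors with $\sum|w_i|\le r$. Fix an itinerary. It determines the primitive segments, the angles $\psi$ and the positions of the turns.

We encode $(S,\gamma)$ injectively by moving along $\gamma$ and altering the surface behind us. At each stage the \emph{state} consists of an STS $Y$ with $n$ labeled squares, possibly disconnected, and a list $(e_0,\dots,e_j)$ of parallel prongs of $Y$. Here $j$ is the number of turns passed, $e_j$ is the prong along which $\gamma$ continues, and repetitions are allowed. Let $\zeta$ be the product of the transpositions $(e_{i-1}\,e_i)$, in an order that depends only on the itinerary and is specified below. Let $\varrho$ be the turning permutation of $Y$ in the direction of the list, and let $r'$ be the length of the remaining part of $\gamma$. We maintain two conditions.
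\begin{enumerate}
\item[(a)] The permutation $\zeta^{-1}\varrho$ has $s+j$ cycles.
\item[(b)] The open ball of radius $r'$ about $o$ has not been altered, and no listed prong is based in it.
\end{enumerate}
Initially $Y=S$, and the list consists of the first prong of $\gamma$.

\emph{One step.} Let $w$ be the holonomy of the next primitive segment of $\gamma$, and let $y'$ be its end. Each prong in the direction of $w$ starts a segment with holonomy $w$, and these segments have disjoint interiors. We use the same name for the segment, its starting prong and its ending prong. Cut along the listed segments, and glue the left bank of each $e$ to the right bank of $\zeta(e)$. The result $Y'$ is again a cover of the square torus branched over one point. Its squares are labeled through the fiber over a fixed generic point of the torus, which the operation does not touch.

By (b), the listed segments start at distance at least $r'$ from $o$. They therefore avoid the open ball of radius $r'-|w|$, and none of them starts at $y'$. Paths shorter than $r'-|w|$ from $o$ cannot reach the cuts, so this ball is also a ball of $Y'$.

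Let $Y^\circ$ be the intermediate surface in which only the first halves of the segments are reglued. Name its starting prongs after their left banks. Its turning permutation on them is then $\zeta^{-1}\varrho$. So its turning permutation $\varrho^\circ$ on the ending prongs also has $s+j$ cycles. The cone at $y'$ is the same in $S$, $Y$ and $Y^\circ$, so $\bar e=e_j$ and $\bar f$ lie in one cycle of $\varrho^\circ$.

Name each ending prong of $Y'$ after the old ending prong with which it shares its counterclockwise side if $\psi\ge0$, and its clockwise side if $\psi<0$. The turning permutation of $Y'$ on these prongs is
$$\varrho'=\zeta\varrho^\circ\quad\text{if }\psi\ge0,\qquad\qquad\varrho'=\varrho^\circ\zeta\quad\text{if }\psi<0 .$$
Regard the list as a list of ending prongs of $Y'$. If $y'$ is not a turn, keep the list and $\zeta$. If it is a turn, append $e_{j+1}=\bar f$ and put $t=(e_j\,e_{j+1})$. Replace $\zeta$ by $\zeta t$ if $\psi\ge0$, and by $t\zeta$ if $\psi<0$. The new $\zeta^{-1}\varrho'$ is then conjugate to $t\varrho^\circ$, which has $s+j+1$ cycles.

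Finally, turn all listed prongs through $\psi$ in $Y'$. The last one becomes $f$, because it leaves from the side after which it is named and crosses no cut. Conditions (a) and (b) hold for the new state. In the last step, where $y'=o$, we take $\psi=0$ and append nothing.

\emph{Counting.} Given the itinerary, each step can be undone: turn back, drop the last prong if there was a turn, and reverse the regluing, which the list determines. So the final state determines $S$ and $\gamma$.

To count final states, turn the list to direction $\pi/4$, where prongs are squares. There are at most $n^{J+1}$ lists. By (a), each list allows $\stir n{s+J}$ values of $\varrho$, and hence of the commutator of $Y$. Each value has at most $s+2J$ cycles, and $J\le r$, so Lemma \ref{lem:count} allows $O(n!)$ surfaces for each. By \eqref{eq:omega} and Lemma \ref{lem:stats}(1), the expected number of pairs $(y,o)$ with the given itinerary is at most $Cn\,m_n^J$.

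Summing over itineraries and using \eqref{eq:malthus} for $m_n$ and $h_n$, we obtain the bound
$$Cn\sum_{J\le r}m_n^J\,e^{h_nr}\Big(\sum_{w\ne0}e^{-h_n|w|}\Big)^{J+1}\le Cnre^{h_nr}.\qedhere$$
\end{proof}

Let $x,x'$ be independent uniform squares. A vertex of degree at most $K$ is the bottom left corner of at most $K$ squares. So the corners of $x$ and $x'$ are within distance $r$ with probability at most
$$2\Pr[k(x)>K]+CK^2re^{h_nr}/n .$$
Take $r=(1-\eps)\log(n)/h$, and let $n\to\infty$ and then $K\to\infty$. This proves the lower bound in the Distance Theorem.

\subsection{Growth in the limit plane}
A \textbf{window} at a vertex is a half-open interval of prongs of angular length $2\pi$. Fix a window at the root of $\Pi_z$. Let $N(R)$ be the number of vertices other than $o$, within distance $R$, whose geodesic from $o$ starts in that window. Given the degree of $o$, disjoint windows give independent copies of $N(R)$.

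\begin{lemma}\label{lem:growth}
For all large $R$ we have $\EE N(R)\ge ce^{hR}$ and $\EE N(R)^2\le Ce^{2hR}$. Consequently the number of vertices within distance $R$ of the root has second moment at most $Ce^{2hR}$.
\end{lemma}

\begin{proof}
A window contains each primitive direction once. At a vertex of degree $k$, a geodesic continues at an angle in $[\pi,2\pi k-\pi]$. That is, it either goes straight on with angle $\pi$, or enters one of $k-1$ windows. Therefore
$$N(R)=\sum_{0<|w|\le R}\Big(1+\sum_{i=1}^{k_w-1}N_{w,i}(R-|w|)\Big),$$
where $w$ ranges over $\ZZ^2$, the $k_w$ are geometric, the $N_{w,i}$ are copies of $N$, and all of these are independent.

By \eqref{eq:malthus}, the numbers $me^{-h|w|}$ are the probabilities of a law on $\ZZ^2\setminus\{0\}$. Let $\Sigma_J$ be the sum of the lengths of $J$ independent samples from it. Iterating the recursion gives
$$e^{-hR}\,\EE N(R)=\frac1m\sum_{J\ge1}\EE\big[e^{-h(R-\Sigma_J)};\ \Sigma_J\le R\big].$$
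The steps are at least $1$, so this is bounded above. They have finite mean, so it is bounded below for large $R$ by the renewal theorem.

The recursion also shows that $\nu(R)=e^{-2hR}\Var N(R)$ satisfies
$$\nu(R)\le C+m\sum_{0<|w|\le R}e^{-2h|w|}\,\nu(R-|w|)\le C+e^{-h}\sup_{R'\le R-1}\nu(R').$$
Hence $\nu$ is bounded. The last claim follows by summing over the $k(o)$ windows at the root.
\end{proof}

\subsection{Good vertices}
Fix $0<h'<h$. By Sinkhorn's theorem \cite{Sin}, in its symmetric form, there is a function $a:V\to(0,\infty)$ for which the matrix
$$\mu(x,y)=a(x)\,a(y)\,e^{-h'd(x,y)}\qquad(x,y\in V)$$
has all row and column sums equal to $1$. One finds $a$ by minimizing $\frac12\sum\mu(x,y)-\sum\log a(x)$. The diagonal entries show that $a\le1$. The identity $1/a(x)=\sum_ya(y)e^{-h'd(x,y)}$ shows that $\log a$ is $h'$-Lipschitz.

Let $a_0$ be a median of $a$. Apply Proposition \ref{prop:expand}(2) to the sets $\{a\ge a_0\}$ and $\{a\le a_0\}$. For every $\delta>0$ we obtain a constant $A$ such that w.h.p.\ the set
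$$G=\{y\in V:\ a_0/A\le a(y)\le Aa_0\}$$
omits at most $\delta n$ vertices. For $W\subset V$, let $B_R(W)$ be the set of vertices within distance $R$ of $W$.

Given constants $c_1,A,R,\Delta$, call a vertex $y$ \textbf{good} if:
\begin{enumerate}
\item the ball of radius $2R+4$ about $y$ is embedded and meets at most $\Delta$ squares;
\item $y\in G$, and $y$ has degree $14$;
\item there are seven windows at $y$, separated by gaps of angle $2\pi$, such that each contains the initial prongs of the geodesics to at least $c_1e^{hR}$ vertices of $G\cap B_R(y)$.
\end{enumerate}

\begin{lemma}\label{lem:good}
There are $c_1,\delta_1>0$ and $A<\infty$ such that for every large $R$ there is $\Delta$ for which w.h.p.\ at least $\delta_1n$ vertices are good.
\end{lemma}

\begin{proof}
Call $y$ \emph{rich} if it satisfies the three conditions with $G$ replaced by $V$ and $c_1$ by $3c_1$. By Lemma \ref{lem:growth} and the Paley--Zygmund inequality, we can choose $c_1$ so that $\Pr[N(R)\ge3c_1e^{hR}]$ is bounded below for large $R$. The root of $\Pi_z$ has degree $14$ with positive probability, and the seven windows are independent. By the Local Limit Theorem there is $\delta_1>0$, independent of $R$, such that w.h.p.\ at least $3\delta_1n$ vertices are rich, provided $\Delta=\Delta(R)$ is large.

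Call a vertex $u$ \emph{heavy} if $|B_R(u)|>\Lambda e^{hR}$, where $\Lambda$ is a constant. If $u$ is within distance $R$ of a rich vertex, then $|B_R(u)|\le4\Delta$. The number of pairs $(y,u)$ with $y$ rich, $u$ heavy and $d(y,u)\le R$ is thus at most
$$\sum_u|B_R(u)|\,\one\big[\Lambda e^{hR}<|B_R(u)|\le4\Delta\big].$$
By the Local Limit Theorem and Lemma \ref{lem:growth}, this is w.h.p.\ at most $Cne^{hR}/\Lambda$. Choose $\Lambda$, independent of $R$, so that at most $\delta_1n$ rich vertices have $c_1e^{hR}$ or more heavy vertices within distance $R$.

The number of pairs $(y,u)$ with $d(y,u)\le R$, where $u\notin G$ is not heavy, is at most $\delta n\Lambda e^{hR}$. So at most $\delta\Lambda n/c_1$ vertices $y$ have $c_1e^{hR}$ or more such $u$. Choose $\delta$ with $\delta(1+\Lambda/c_1)\le\delta_1$, which fixes $A$. After also discarding the vertices outside $G$, at least $\delta_1n$ rich vertices remain, and all of them are good.
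\end{proof}

The next lemma says that a set made of small clusters of good vertices grows at the full rate $h$.

\begin{lemma}\label{lem:spread}
Fix $M\ge8\Delta$ and put $b=C_0n/\log(M/4\Delta)$. The following holds w.h.p. Let $U$ be a set of good vertices, and join two of them if their distance is at most $2R+4$. If each component has at most $n/M$ elements, then
$$|B_R(U)\cap G|\ge\frac{c_1}7\,e^{hR}\,(|U|-6b).$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the union of the geodesics from each $y\in U$ to the vertices of $B_R(y)$. With a node at every vertex and every crossing, it is a finite graph embedded in $S$. It lies in the union of the closed squares that meet the balls of radius $R$ about $U$. The sides of these squares form a graph whose components have at most $4\Delta n/M$ edges. So $\rk\Gamma\le b$ by Proposition \ref{prop:rank}.

Assign each node of $\Gamma$ to the point of $U$ nearest to it in the path metric of $\Gamma$, breaking ties by a fixed order on $U$. The resulting cells are connected. Let $Q$ be the simple graph on $U$ that records which cells are adjacent, and let $E$ be its number of edges. Keep a spanning tree of each cell and one edge for each adjacent pair of cells, and contract the trees. This embeds $Q$ in $S$ with $\rk Q\le b$.

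If $S\setminus Q$ has more than one component, each component is bordered by a cycle of $Q$, and so by at least three edges. The kernel of $H_1(Q)\to H_1(S)$ therefore has dimension at most $2E/3$. Hence $E-|U|\le b+2E/3$, that is, $E\le3|U|+3b$. It follows that at least $(|U|-6b)/7$ points of $U$ have at most six neighbors in $Q$.

Let $y$ be such a point. Suppose that a geodesic of $\Gamma$ starting in one of the seven windows at $y$ leaves the cell of $y$. Let $p$ be its first node outside the cell. Then $p$ lies in the cell of a neighbor $y'$, and $d(p,y')\le d(p,y)\le R$. All of this takes place in an embedded ball about $y$. The angle at $y$ between $[y,p]$ and $[y,y']$ is less than $\pi$, since otherwise $d(p,y')=d(p,y)+d(y,y')$. So the direction of $[y,y']$ is at an angle less than $\pi$ from the window. As the gaps have angle $2\pi$, each neighbor does this for at most one window.

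Thus for at least one window at $y$, all the geodesics stay in the cell of $y$. That cell then contains at least $c_1e^{hR}$ vertices of $G\cap B_R(y)$. Since the cells are disjoint, the lemma follows.
\end{proof}

\subsection{The upper bound}
Work on the event that the conclusions of the last two lemmas hold. For $x\in V$ and an integer $r\ge0$, define the level set
$$K_{x,r}=\{y\text{ good}:\ r\le d(x,y)<r+1\}.$$
Let $\mathcal K$ be the family, indexed by $(x,r)$, of the nonempty level sets with at most $n/M$ elements. We will show that these carry little of the mass of $\mu$.

For $K=K_{x,r}$ put $\omega_K=\min_{y\in K}\mu(x,y)$. The column sums of $\mu$ and the definition of $G$ give
\begin{equation}\label{eq:weights}
\sum_{K\ni y}\omega_K\le1\quad(y\in V),\qquad\qquad\mu(x,y)\le A^2e^{h'}\omega_K\quad(y\in K).
\end{equation}
If $u\in B_R(K)\cap G$, then $\mu(x,u)\ge A^{-2}e^{-h'R}\omega_K$. For given $x$ and $u$, at most $2R+2$ values of $r$ have $u\in B_R(K_{x,r})$. The row sums of $\mu$ therefore give
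\begin{equation}\label{eq:upper}
\sum_{K\in\mathcal K}\omega_K\,|B_R(K)\cap G|\le(2R+2)A^2e^{h'R}\,n .
\end{equation}

For a bound in the other direction, let $\eta=1/(8\Delta)$ and select each $K\in\mathcal K$ independently with probability $\eta\,\omega_K$. Let $U$ consist of the points $y$ that lie in a selected set and are at distance more than $2R+4$ from every other selected set. At most $4\Delta$ vertices lie within distance $2R+4$ of a good vertex. So by \eqref{eq:weights}, a given point of a selected set belongs to $U$ with conditional probability at least $1/2$. Taking expectation over the selection only,
$$\EE|U|\ge\frac\eta2\sum_{K\in\mathcal K}\omega_K|K| .$$
Points of $U$ at distance at most $2R+4$ belong to the same selected set, so Lemma \ref{lem:spread} applies to $U$. Also $B_R(U)$ is covered by the sets $B_R(K)$ with $K$ selected. Hence
$$\eta\sum_{K\in\mathcal K}\omega_K|B_R(K)\cap G|\ \ge\ \frac{c_1}7e^{hR}\Big(\frac\eta2\sum_{K\in\mathcal K}\omega_K|K|-6b\Big).$$
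Combining this with \eqref{eq:weights} and \eqref{eq:upper} gives
$$\sum_{K_{x,r}\in\mathcal K}\ \sum_{y\in K_{x,r}}\mu(x,y)\ \le\ A^2e^{h'}\Big(\frac{14}{c_1}(2R+2)A^2e^{-(h-h')R}+\frac{96\,C_0\,\Delta}{\log(M/4\Delta)}\Big)\,n .$$
The constants $A$, $c_1$ and $\delta_1$ do not depend on $R$. We choose first $R$, which fixes $\Delta$, and then $M$, so that the right side is at most $\delta_1n/3$.

The pairs $(x,y)$ with $y$ good have total $\mu$-mass at least $\delta_1n$. Put
$$r_*=\frac{\log n+\log(3/\delta_1)}{h'} .$$
Since $a\le1$, the pairs with $d(x,y)\ge r_*$ have mass at most $n^2e^{-h'r_*}=\delta_1n/3$. So mass at least $\delta_1n/3$ lies on pairs $(x,y)$ with $d(x,y)<r_*$ for which $y$ belongs to a level set $K_{x,r}$ with more than $n/M$ elements. Each row of $\mu$ has mass $1$. Therefore the set
$$W=\{x\in V:\ |B_{r_*+1}(x)|>n/M\}$$
has at least $\delta_1n/3$ elements.

Finally, let $0<\eps<\min(\delta_1/3,1/M)$, and take $\rho$ from Proposition \ref{prop:expand}(2) with $\eps$ in place of $\delta$. Given the surface, with probability at least $1-\eps$ the point $p$ is within distance $\rho$ of some $x\in W$. Given also $p$ and $x$, with probability at least $1-\eps$ the point $q$ is within distance $\rho$ of $B_{r_*+1}(x)$. Hence
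$$\Pr\big[d(p,q)>r_*+1+2\rho\big]\le2\eps+o(1).$$
As $\eps>0$ and $h'<h$ were arbitrary, this proves the upper bound and completes the proof of the Distance Theorem. \qed

\end{document}
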